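\documentclass[oneside,english]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\les}{\lesssim}
\newcommand{\weak}{\rightharpoonup}
\newcommand{\na}{\nabla}
\newcommand{\De}{\Delta}
\newcommand{\ep}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Energy-critical NLS outside a convex obstacle]{Global well-posedness and scattering of the energy-critical nonlinear Schr\"odinger equations outside a convex obstacle in higher dimensions}
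\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global well-posedness and scattering for the energy-critical nonlinear Schr\"odinger equation outside a smooth strictly convex obstacle in $\R^d$, for every $d\ge4$ and without symmetry. The result covers all finite-energy data in the defocusing case, and all data below the Euclidean ground state in the focusing case. The defocusing result is new for $d\ge5$, and the focusing result is new for every $d\ge4$.

In these dimensions the dispersive estimate is false outside a ball, so the usual route to a high-dimensional stability theory is closed. We use instead the weak-limit method introduced by Kwak for tori. We supply it with an extinction lemma for convex obstacles and with a sharp scattering theorem on the half-space.
\end{abstract}

\maketitle

\section{Introduction}

Let $\OO\subset\R^d$ be a compact convex body whose boundary is smooth and has positive principal curvatures. Assume $0\in\OO$ and put $\Om=\R^d\setminus\OO$. We study the Dirichlet problem
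\begin{equation}\label{NLS}
\begin{cases}
iu_t+\De u=\mu|u|^{\frac4{d-2}}u=:F(u),\\
u|_{\partial\Om}=0,\qquad u(0)=u_0\in\dot H^1_0(\Om).
\end{cases}\tag{NLS}
\end{equation}
The equation is defocusing for $\mu=1$ and focusing for $\mu=-1$. It conserves the energy
\[
E(u)=\int\frac12|\na u|^2+\frac{\mu}{2^*}|u|^{2^*}\,dx,\qquad 2^*=\frac{2d}{d-2}.
\]

For large data, the defocusing problem was solved for $d=3$ by Killip, Visan and Zhang \cite{KVZ}, and was treated for $d=4$ by Dodson \cite{Dod-obs}. For $d\ge5$, the only large-data results we know concern radial solutions outside a ball in dimensions $5$ and $7$ \cite{LXZ}; see \cite{LSZ} for the radial case with $d=3$. We know of no result reaching the ground state threshold for the focusing problem without symmetry.

Our first theorem settles the defocusing problem in all remaining dimensions.

\begin{thm}\label{thm:def}
Let $d\ge4$ and $\mu=1$. For every $u_0\in\dot H^1_0(\Om)$, \eqref{NLS} has a unique global solution $u\in C(\R;\dot H^1_0(\Om))$ with finite $L^{2(d+2)/(d-2)}_{t,x}$ norm. It depends continuously on $u_0$ and satisfies
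\begin{equation}\label{eq:main}
\norm u_{L^{\frac{2(d+2)}{d-2}}(\R\times\Om)}\le C(E(u_0)).
\end{equation}
Moreover, there are $u_\pm\in\dot H^1_0(\Om)$ such that $\norm{u(t)-e^{it\De_\Om}u_\pm}_{\dot H^1}\to0$ as $t\to\pm\infty$.
\end{thm}

For the focusing sign, the threshold is given by the Euclidean ground state
\[
W(x)=\Big(1+\frac{|x|^2}{d(d-2)}\Big)^{-\frac{d-2}2}.
\]

\begin{thm}\label{thm:foc}
Let $d\ge4$ and $\mu=-1$. The conclusions of Theorem \ref{thm:def} hold for all $u_0\in\dot H^1_0(\Om)$ with
\begin{equation}\label{eq:sub}
E(u_0)<E(W)\quad\text{and}\quad\norm{\na u_0}_{L^2(\Om)}<\norm{\na W}_{L^2(\R^d)}.
\end{equation}
\end{thm}

\begin{rem}
The threshold is optimal for \eqref{eq:main}; see Remark \ref{rem:sharp}. Both theorems are also proved on the half-space. The curvature assumption on $\OO$ enters only through the Strichartz estimates of \cite{Iva}.
\end{rem}

On $\R^d$, the defocusing theorem is due to Bourgain \cite{Bou} for radial data in dimensions $3$ and $4$, and to \cite{CKSTT,RV,Vis} in general. The focusing theorem is due to Kenig and Merle \cite{KM} for radial data with $3\le d\le5$, and to \cite{KV,Dod-foc} for general data with $d\ge4$. These results have been transferred to other geometries by profile decompositions; see \cite{IPS,KVZ,Jao}, and the recent work \cite{ZZZ} on hyperbolic spaces of high dimension. For other powers outside a three-dimensional convex obstacle, see \cite{PV,KVZ-foc,LiuSZ}. Such a transfer normally needs:

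\medskip
(1) a stability theory in the energy space;

(2) decay of concentrated linear waves, uniformly in their scale and position;

(3) spacetime bounds in each limiting geometry.
\medskip

Each of these meets an obstruction in our setting.

\medskip
(i) For $d\ge7$, the Euclidean stability theory \cite{TV} relies on exotic Strichartz estimates, which come from the dispersive estimate. For $d\ge4$ the dispersive estimate fails outside a ball \cite{IL}.

(ii) The substitute for dispersion in \cite{KVZ} is a long three-dimensional construction with Gaussian beams.

(iii) One limiting geometry is the half-space. Odd reflection doubles the energy, so for $\mu=-1$ the Euclidean theorem covers only half of the range \eqref{eq:sub}.
\medskip

To avoid (i), we use the method of Kwak \cite{Kwak}, who proved global well-posedness on high-dimensional tori without a stability theory. A solution with a large spacetime norm concentrates on many disjoint time intervals. Suppose that the weak limits at these concentrations obey a common spacetime bound. Then each concentration is also visible in the \emph{linear} evolution of the initial data, and this contradicts the Strichartz estimate. The cutoff solutions, the weak scattering lemma and the iterated limit below are adapted from \cite{Kwak}. So is their use for a Palais--Smale condition, which appears for $\R^d$ in \cite[Appendix A]{Kwak}. Here the domain changes along both limits, and the method is used to show that the limits with large norm must live on $\Om$ itself.

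For (ii), we prove an extinction lemma in the mass-critical Strichartz norm. Near the obstacle it follows from the pseudoconformal inequality. Far from the obstacle, we discard the glancing directions and write down one reflected wave, which is accurate for all later times.

For (iii), we show that a minimal counterexample on the half-space must have a large normal derivative on the boundary. Otherwise its extension \emph{by zero}, which has the same energy, would be close to a Euclidean solution. A momentum identity bounds the normal derivative from above, and an argument in the style of \cite{Bou,Tao} gives a contradiction.

Section \ref{sec:prelim} collects the local theory and the results that we quote. Section \ref{sec:limits} treats weak limits on varying domains. Section \ref{sec:ext} proves the extinction lemma. Section \ref{sec:gwp} contains the main argument.

\section{Preliminaries}\label{sec:prelim}

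\subsection{Notations}
Throughout, $d\ge4$ and
\[
a=\frac4{d-2},\qquad p=\frac{2(d+2)}d,\qquad q=\frac{2(d+2)}{d-2}.
\]
Let $\HH=\{x_d>0\}$. We denote by $\DD$ the family of domains $D=\R^d\setminus K$, where $K$ is empty, a closed half-space, or of the form $\lambda\OO+y$ with $\lambda>0$ and $y\in\R^d$. We write $\De_D$ for the Dirichlet Laplacian, and $\nu$ for the unit normal on $\partial D$ that points into $D$. We consider \eqref{NLS} on every $D\in\DD$. Functions on $D$ are extended by zero to $\R^d$, and $\weak$ denotes weak convergence in $\dot H^1(\R^d)$. For an interval $I$, set
\[
\norm u_{S(I)}=\norm u_{L^q(I\times\R^d)},\qquad\norm u_{Y(I)}=\norm{\na u}_{L^p(I\times\R^d)}.
\]
These norms and the energy are invariant under $u\mapsto\lambda^{\frac{d-2}2}u(\lambda^2t,y+\lambda x)$.

Implicit constants may depend on $d$, on $\OO$, and on an energy bound $E_0$ when one has been fixed. We fix a smooth nonincreasing function $\chi$ on $[0,\infty)$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. We also fix a real even $\varphi\in C_c^\infty(B_1)$ with $\int\varphi=1$, and put $\varphi_N=N^d\varphi(N\cdot)$.

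\subsection{Strichartz estimates and local theory}

\begin{prop}[\cite{Iva,KVZ-riesz}]
Uniformly in $D\in\DD$, a solution of $iu_t+\De_Du=f$ on any interval $I\ni t_0$ satisfies
\begin{equation}\label{eq:str}
\norm u_{L^\infty L^2}+\norm u_{L^p_{t,x}}\les\norm{u(t_0)}_{L^2}+\norm f_{L^1L^2+L^{p'}_{t,x}}.
\end{equation}
Moreover, for $1<r<d$ and $f$ in the closure of $C_c^\infty(D)$ for the norm $\norm{\na f}_{L^r}$,
\begin{equation}\label{eq:riesz}
\norm{(-\De_D)^{1/2}f}_{L^r}\sim_r\norm{\na f}_{L^r}.
\end{equation}
\end{prop}

On $\Om$, \eqref{eq:str} is the global estimate of Ivanovici \cite{Iva} combined with the Christ--Kiselev lemma, and \eqref{eq:riesz} is the case $s=1$ of the main theorem of \cite{KVZ-riesz}. Both are invariant under dilations and translations. On $\R^d$ they are classical, and on half-spaces they follow by reflection. Since $p<d$, \eqref{eq:riesz} applies to $r=p$ and $r=p'$.

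The next lemma is a refined Sobolev inequality, proved by Hedberg's argument \cite{Hed}.

\begin{lem}\label{lem:sob}
Let $N_0>0$ and $\beta=\sup_{t\in I,\,N\ge N_0}N^{-\frac{d-2}2}\norm{\varphi_N*u(t)}_{L^\infty}$. Then
\begin{equation}\label{eq:refined}
\norm u_{S(I)}\les\beta^{\frac2d}\norm u_{Y(I)}^{\frac{d-2}d}+(N_0^2|I|)^{\frac1q}\norm{\na u}_{L^\infty L^2}.
\end{equation}
In particular,
\begin{equation}\label{eq:SY}
\norm u_{S(I)}\les\norm{\na u}_{L^\infty L^2}^{\frac2d}\norm u_{Y(I)}^{\frac{d-2}d}.
\end{equation}
\end{lem}

\begin{proof}
Let $m$ be the Hardy--Littlewood maximal function of $\na u(t)$. For every $N$ we have $|u|\les N^{-1}m+|\varphi_N*u|$. Choosing $N=\max\{N_0,(m/\beta)^{2/d}\}$ at each point gives
\[
|u|\les\beta^{2/d}m^{(d-2)/d}+|\varphi_{N_0}*u|.
\]
Now use $q(d-2)/d=p$, the maximal inequality, and $\norm{\varphi_{N_0}*u(t)}_{L^q}\les N_0^{2/q}\norm{u(t)}_{L^{2^*}}$. This proves \eqref{eq:refined}. For \eqref{eq:SY}, note that $\beta\les\norm u_{L^\infty L^{2^*}}$ and let $N_0\to0$ on bounded subintervals.
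\end{proof}

H\"older's inequality gives
\begin{equation}\label{eq:nonlin}
\begin{gathered}
\norm{\na F(u)}_{L^{p'}_{t,x}}\les\norm u_S^a\norm u_Y,\qquad\norm{F(u)}_{L^2_{t,x}}=\norm u_S^{1+a},\\
\norm{F(u)-F(v)}_{L^{p'}_{t,x}}\les(\norm u_S^a+\norm v_S^a)\norm{u-v}_{L^p_{t,x}}.
\end{gathered}
\end{equation}
A \emph{solution} on $I$ is a function $u\in C(I;\dot H^1_0(D))$ that has finite $Y$ norm on compact subintervals and satisfies the Duhamel formula.

\begin{lem}\label{lem:local}
The following hold uniformly in $D\in\DD$.

\textup{(a)} For each $B>0$ there is $\eta_0(B)>0$ with the following property. If $0\in I$, $\norm{\na u_0}_{L^2}\le B$ and $\norm{e^{it\De_D}u_0}_{Y(I)}\le\eta\le\eta_0$, then there is a solution on $I$ with $u(0)=u_0$, $\norm u_{Y(I)}\le2\eta$ and $\norm{\na u}_{L^\infty L^2}\le2B$. Solutions are unique and conserve the energy.

\textup{(b)} If a solution satisfies $\norm{\na u}_{L^\infty L^2}\le B$ and $\norm u_{S(I)}\le M$, then $\norm u_{Y(I)}\le C(B,M)$, and $e^{-it\De_D}u(t)$ converges in $\dot H^1_0$ at both ends of $I$. If $\sup I=\infty$, then $\norm{e^{it\De_D}u(T)}_{Y([0,\infty))}\to0$ as $T\to\infty$. The same holds backward in time.
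\end{lem}

\begin{proof}
(a) By exhaustion, we may assume that $I$ is bounded. Consider the functions $u$ that obey the two stated bounds and satisfy $u-e^{it\De_D}u_0\in L^p_{t,x}$. They form a complete metric space under the $L^p_{t,x}$ distance. By \eqref{eq:SY}, their $S$ norm is small when $\eta_0$ is small. Since $F(u)\in L^2_{t,x}\subset L^1L^2$, the estimates \eqref{eq:str}, \eqref{eq:riesz} and \eqref{eq:nonlin} show that the Duhamel map preserves this space and is a contraction.

The same difference estimate gives uniqueness, even among Duhamel solutions in $C\dot H^1_0\cap S$. Energy conservation follows by regularization as in \cite{Oza}: the only terms that arise are $\langle\na u,\na F(u)\rangle$ and $\norm{F(u)}_{L^2}^2$, and both are integrable in time.

(b) On every compact subinterval, $\norm u_Y\les B+\norm u_S^a\norm u_Y$. Splitting $I$ into pieces of small $S$ norm gives the first claim. Hence $\na F(u)\in L^{p'}(I\times D)$, and the other claims follow from \eqref{eq:str} and \eqref{eq:riesz}.
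\end{proof}

We will use the following consequence of (a) and \eqref{eq:SY}. For any solutions $u_n$,
\begin{equation}\label{eq:short}
u_n(0)\to\phi\text{ in }\dot H^1\text{ and }\tau_n\to0\quad\Longrightarrow\quad\norm{u_n}_{S([0,\tau_n])}\to0.
\end{equation}

\subsection{Energy trapping}
We treat the two signs together. If $\mu=1$, put $E_*=\infty$ and call every $f\in\dot H^1$ \emph{admissible}. If $\mu=-1$, put $E_*=E(W)$ and call $f$ admissible if it satisfies \eqref{eq:sub}.

\begin{lem}\label{lem:energy}
Let $E_0<E_*$.

\textup{(a)} If $f$ is admissible and $E(f)\le E_0$, then
\[
\norm{\na f}_{L^2}^2\le dE(f)\quad\text{and}\quad\int|\na f|^2+\mu|f|^{2^*}\,dx\gtrsim\norm{\na f}_{L^2}^2.
\]
A solution that is admissible at one time is admissible at all times.

\textup{(b)} If $f_n$ are admissible, $E(f_n)\le E_0$ and $f_n\weak f$, then $f$ is admissible and
\begin{equation}\label{eq:decouple}
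E(f)+\frac1d\limsup_n\norm{\na(f_n-f)}_{L^2}^2\le\limsup_nE(f_n).
\end{equation}
\end{lem}

\begin{proof}
Let $\mu=-1$; the other case is easier. The sharp Sobolev inequality reads
\[
\norm f_{L^{2^*}}^{2^*}\le\big(\norm{\na f}_{L^2}/\norm{\na W}_{L^2}\big)^a\norm{\na f}_{L^2}^2,
\]
and $E(W)=\frac1d\norm{\na W}_{L^2}^2$. Thus $E(f)\ge\frac1d\norm{\na f}_{L^2}^2$ whenever $\norm{\na f}_{L^2}\le\norm{\na W}_{L^2}$. In particular, in (a) we have $\norm{\na f}_{L^2}^2\le dE_0<\norm{\na W}_{L^2}^2$. This gives both inequalities, and the last claim of (a) follows by continuity.

For (b), the Brezis--Lieb lemma gives $E(f_n)=E(f)+E(f_n-f)+o(1)$. Weak convergence gives $\limsup\norm{\na(f_n-f)}_{L^2}^2\le dE_0$. Hence $E(f_n-f)\ge\frac1d\norm{\na(f_n-f)}_{L^2}^2$ for large $n$.
\end{proof}

\subsection{Global well-posedness on $\R^d$}
For $D\in\DD$ and $E<E_*$, define
\[
L_D(E)=\sup\big\{\norm u_{S(I)}:u\text{ is an admissible solution on }I\times D,\ E(u)\le E\big\}.
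\]
By Lemma \ref{lem:local}, $L_D(E)$ is finite for small $E$. Our goal is to prove that $L_\Om(E)<\infty$ for all $E<E_*$. We use the Euclidean theorems in the following form.

\begin{prop}[\cite{RV,Vis,KV,Dod-foc}]\label{prop:euclid}
For $d\ge4$ and either sign, $L_{\R^d}(E)<\infty$ for all $E<E_*$.
\end{prop}

\subsection{Momentum identities}
Let $X$ be a smooth real vector field, and let $w$ be a regular Dirichlet solution of $iw_t+\De w=f$. Integration by parts gives
\begin{align}
\frac d{dt}\im\int_DX\cdot\bar w\na w
&=\int_D2\re\,\partial_jX_k\,\partial_j\bar w\,\partial_kw-\frac12(\De\dv X)|w|^2\label{eq:mom}\\
&\quad+\int_{\partial D}(X\cdot\nu)|\partial_\nu w|^2+\re\int_D\bar f\,(2X\cdot\na w+w\dv X).\notag
\end{align}
For $x_d>0$ and $R>0$, define the mass in a slab by
\[
m_R(f)=\norm{\chi(x_d/R)f}_{L^2(\HH)}.
\]
Hardy's inequality $\norm{f/x_d}_{L^2}\le2\norm{\na f}_{L^2}$ and dominated convergence show that, for $f\in\dot H^1_0(\HH)$,
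\begin{equation}\label{eq:hardy}
m_R(f)\les R\norm{\na f}_{L^2},\qquad m_R(f)=o(R)\quad\text{as }R\to\infty.
\end{equation}

\begin{lem}\label{lem:mom}
Let $u$ be an admissible solution on a compact interval $I$, with $E(u)\le E_0<E_*$.

\textup{(a)} If $D=\Om$ and $\OO\subset B_R$, then
\begin{equation}\label{eq:virial}
\int_I\norm{\na u}_{L^2}^2\,dt\les R^2+\int_I\int_{|x|>R}|\na u|^2+|u|^{2^*}+\frac{|u|^2}{|x|^2}\,dx\,dt.
\end{equation}

\textup{(b)} If $D=\HH$, then the extension of $u$ by zero satisfies
\begin{equation}\label{eq:flux}
iu_t+\De u=F(u)+h\,\delta_{\partial\HH},\qquad\norm h_{L^2(I\times\partial\HH)}^2\les|I|^{1/2},
\end{equation}
in the sense of distributions on $\R^d$. Moreover,
\begin{equation}\label{eq:mass}
|m_R(u(t))-m_R(u(t'))|\les|t-t'|/R.
\end{equation}
\end{lem}

\begin{proof}
Apply \eqref{eq:mom} to $w=P_\ep u$ and $f=P_\ep F(u)$, where $P_\ep=1_{[\ep,1/\ep]}(-\De_D)$. As $\ep\to0$, we have $w\to u$ in $C(I;\dot H^1_0)$ and $f\to F(u)$ in $L^2_{t,x}$. For the fields $X$ below, Hardy's inequality shows that every term other than the boundary integral converges after integration in time. The last term of \eqref{eq:mom} converges to $\frac{2\mu}d\int\dv X\,|u|^{2^*}$.

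For (a), take $X=\chi(|x|/R)x$. By convexity, $X\cdot\nu\ge0$, so the boundary term can be dropped. The momentum on the left is $O(R^2)$. The remaining terms equal $2\int|\na u|^2+\mu|u|^{2^*}$, up to the error in \eqref{eq:virial}. Now use Lemma \ref{lem:energy}(a).

For (b), take $X=\chi(x_d/R)e_d$. The momentum is $O(R)$ and the interior terms are $O(1/R)$. Hence
\[
\limsup_{\ep\to0}\norm{\partial_\nu P_\ep u}_{L^2(I\times\partial\HH)}^2\les R+|I|/R.
\]
Choose $R=|I|^{1/2}$, and let $h$ be a weak limit of $\partial_\nu P_\ep u$. The Laplacian of the zero extension of $w$ is $1_\HH\De w+\partial_\nu w\,\delta_{\partial\HH}$, so \eqref{eq:flux} follows. The same regularization gives
\[
\Big|\frac d{dt}m_R(u)^2\Big|=\Big|2\im\int\partial_d\big(\chi(x_d/R)^2\big)\,\bar u\,\partial_du\Big|\les R^{-1}m_R(u),
\]
which implies \eqref{eq:mass}.
\end{proof}

\section{Limit domains and cutoff solutions}\label{sec:limits}

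\subsection{Limits of domains}
Let $D_n=\R^d\setminus K_n\in\DD$ be domains that meet $B_1$. Along a subsequence, $K_n$ converges locally in the Hausdorff sense to a set $K$ of one of the following types; compare \cite{KVZ}.
\begin{itemize}
\item If $\dist(0,K_n)\to\infty$, then $K$ is empty.
\item Otherwise, $K$ is a point, a set $\lambda\OO+y$, or a half-space, according to whether the diameter of $K_n$ tends to zero, to a positive number, or to infinity. In the last two cases, the boundaries converge smoothly on compact sets.
\end{itemize}
We write $D_n\to D=\R^d\setminus K$, and abbreviate $\De_n=\De_{D_n}$.

A point has zero capacity, so removing it from $\R^d$ changes neither $\dot H^1_0$ nor the Dirichlet Laplacian. We therefore identify a punctured space with $\R^d$, so that $D\in\DD$ in all cases. A \emph{test function} always means an element of $C_c^\infty(\R^d\setminus K)$.

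Test functions are dense in $\dot H^1_0(D)$, and each of them is supported in $D_n$ for large $n$. If $f_n\in\dot H^1_0(D_n)$ and $f_n\weak f$, then $f$ vanishes in the interior of $K$, and hence $f\in\dot H^1_0(D)$.

\subsection{Cutoff solutions}
The following notion is taken from \cite{Kwak}.

\begin{defn}
Let $I$ be a closed interval, possibly empty. A \emph{cutoff solution} $(v,I)$ on $D$ is a Duhamel solution $v\in C(\R;\dot H^1_0(D))$ of
\[
iv_t+\De_Dv=1_I(t)F(v)
\]
with $\norm{\na v}_{L^\infty L^2}+\norm v_{Y(\R)}<\infty$. A sequence of cutoff solutions is \emph{bounded} if this quantity is bounded. The \emph{incoming wave} of $v$ is the linear solution
\[
v^-(t)=v(t)+i\int_{-\infty}^te^{i(t-s)\De_D}1_I(s)F(v(s))\,ds.
\]
\end{defn}

By Lemma \ref{lem:local}(b), an admissible solution on $I$ with finite $S$ norm extends, by the linear flow, to a cutoff solution. Its size is controlled by its energy and its $S(I)$ norm.

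We note that
\begin{equation}\label{eq:inj}
v^-=0\quad\Longrightarrow\quad v=0.
\end{equation}
Indeed, if $v^-=0$, then $\norm v_{Y(J)}\les\norm v_{S(J)}^a\norm v_{Y(J)}$ for $J=(-\infty,T]$. So $v$ vanishes for very negative times, and uniqueness does the rest.

\begin{lem}\label{lem:weak}
Let $D_n\to D$, and let $(v_n,I_n)$ be a bounded sequence of cutoff solutions on $D_n$. Along a subsequence, there is a cutoff solution $(v,I)$ on $D$ such that $1_{I_n}\to1_I$ almost everywhere and
\[
v_n(s_n)\weak v(s)\quad\text{whenever }s_n\to s\in\R.
\]
Moreover, $\norm v_{S(J)}\le\liminf_n\norm{v_n}_{S(J)}$ for every interval $J$.
\end{lem}

\begin{proof}
Pass to a subsequence along which the endpoints of $I_n$ converge in $[-\infty,\infty]$. For a test function $\phi$ and large $n$, the equation shows that $\langle v_n(t),\phi\rangle_{L^2}$ is uniformly Lipschitz in $t$. The Arzel\`a--Ascoli theorem then gives a weakly continuous limit $v\in L^\infty\dot H^1_0(D)$ with the stated convergence.

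By Rellich's theorem, $v_n(t)\to v(t)$ in $L^r_{\rm loc}$ for every $t$ and every $r<2^*$. Since $1+a<2^*$, the function $v$ solves $iv_t+\De v=1_IF(v)$ against test functions. The $S$ and $Y$ norms are lower semicontinuous under this convergence.

It remains to check the Duhamel formula. By \eqref{eq:nonlin}, the linear equation with source $1_IF(v)$ and data $v(0)$ has a Duhamel solution $\tilde v\in C(\R;\dot H^1_0(D))$. The difference $z=v-\tilde v$ solves the free equation against test functions, and $z(0)=0$. Hence $|\langle z(t),\phi\rangle_{L^2}|\les|t|\norm{\na\phi}_{L^2}$, so that $z(t)\in\dot H^{-1}\cap\dot H^1_0\subset L^2$. Thus $z$ is a weak $H^1_0$ solution of the free equation. Its mass is conserved, and so $z=0$.
\end{proof}

Taking $I_n=\emptyset$ shows that the linear flows converge weakly:
\begin{equation}\label{eq:linweak}
f_n\in\dot H^1_0(D_n),\quad f_n\weak f\quad\Longrightarrow\quad e^{it\De_n}f_n\weak e^{it\De_D}f.
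\end{equation}
If $f_n=f$ is a test function, then this convergence is also strong in $L^2$, because the $L^2$ norms agree.

\section{An extinction lemma}\label{sec:ext}

The following lemma replaces the dispersive estimate. Its role is that of the convergence theorem for linear flows in \cite[Section 4]{KVZ}.

\begin{lem}\label{lem:ext}
Let $D_n\to D$, and let $\phi$ be a test function. Then
\begin{equation}\label{eq:ext}
\lim_{T\to\infty}\limsup_{n\to\infty}\norm{e^{it\De_n}\phi}_{L^p(\{|t|>T\}\times D_n)}=0.
\end{equation}
The same holds with $(-\De_n)^{1/2}e^{it\De_n}\phi$ in place of $e^{it\De_n}\phi$.
\end{lem}

\begin{proof}
The heat semigroup is contractive on $L^p$. The formula $(-\De_n)^{1/2}=c\int_0^\infty(1-e^{\tau\De_n})\tau^{-3/2}d\tau$ therefore gives
\[
\norm{(-\De_n)^{1/2}f}_{L^p}^2\les\norm f_{L^p}\norm{\De_nf}_{L^p}.
\]
So the second claim follows from \eqref{eq:ext} and from \eqref{eq:str} applied to $\De\phi$.

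In proving \eqref{eq:ext}, we may restrict to $t>0$ by conjugation, and we may pass to subsequences. The case $K_n=\emptyset$ is trivial. We may thus assume that $\delta_n=\dist(0,K_n)$ is finite, and is either bounded or tends to infinity. Write $u=e^{it\De_n}\phi$.

\medskip
\emph{Case 1: $\delta_n$ is bounded.} We use the pseudoconformal inequality. Choose $y_n\in K_n$ with $|y_n|\les1$, and put
\[
P(t)=\im\int(x-y_n)\cdot\bar u\na u,\qquad G=\norm{\na\phi}_{L^2}^2.
\]
The function $u$ lies in the domain of every power of $\De_n$, and the usual cutoff argument gives $\frac d{dt}\norm{(x-y_n)u}_{L^2}^2=4P$. By convexity, $(x-y_n)\cdot\nu\ge0$ on $\partial K_n$. Applying \eqref{eq:mom} to cutoffs of $X=x-y_n$, we get $P(t)-P(s)\ge2G(t-s)$ for $s\le t$. Therefore
\begin{align*}
\norm{(x-y_n+2it\na)u(t)}_{L^2}^2
&=\norm{(x-y_n)\phi}_{L^2}^2+4\int_0^t\big(P(s)-P(t)\big)\,ds+4t^2G\\
&\le\norm{(x-y_n)\phi}_{L^2}^2.
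\end{align*}
The left side equals $4t^2\norm{\na(e^{-i|x-y_n|^2/4t}u)}_{L^2}^2$. Hence $\norm{u(t)}_{L^{2^*}}\les_\phi t^{-1}$. Interpolation with the mass gives $\norm{u(t)}_{L^p}^p\les_\phi t^{-2}$, which proves \eqref{eq:ext}.

\medskip
\emph{Case 2: $\delta_n\to\infty$.} Here $D=\R^d$. We construct an approximate solution by geometric optics.

\smallskip
\emph{Step 1: Removal of the glancing directions.} The sets $K_n/\delta_n$ lie at distance one from the origin. Along a subsequence they converge, as in Section \ref{sec:limits}, to a nonempty set $\widehat K$. Let $\Sigma\subset S^{d-1}$ be the open set of directions whose ray from the origin enters the interior of $\widehat K$. Let $\Gamma=\partial\Sigma$. If $\widehat K$ is a point, let $\Gamma$ consist of its direction instead. By convexity, $\Gamma$ is a closed null set.

Given $\ep>0$, choose $\psi$ with $\norm{\phi-\psi}_{L^2}<\ep$ and
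\[
\widehat\psi\in C_c^\infty\big(\{\xi\neq0:\xi/|\xi|\notin\Gamma\}\big),
\]
where the Fourier transform is unitary. In Steps 2 and 3, $n$ is large, and constants may depend on $\psi$ but not on $n$ or $t$.

The directions in the support of $\widehat\psi$ form two compact sets. The rays with directions in the first set miss $K_n$. For $\om$ in a fixed neighborhood $\Sigma'\Subset\Sigma$ of the second set, the ray first meets $\partial K_n$ at a point $z(\om)=\rho(\om)\om$, with $\om\cdot\nu\le-c<0$. The reflected direction is
\[
\om^*=\mathcal R\om,\qquad\mathcal R=\mathrm{Id}-2\nu\otimes\nu,\qquad\nu=\nu(z(\om)).
\]
Since the rescaled boundaries converge smoothly, we have $\rho\sim\delta_n$, and all derivatives of $\rho/\delta_n$ and $\om^*$ are bounded on $\Sigma'$.

\smallskip
\emph{Step 2: Coordinates along the reflected rays.} For $\om\in\Sigma'$ and $\ell\ge\rho(\om)$, put
\[
\Phi(\om,\ell)=z(\om)+(\ell-\rho(\om))\,\om^*.
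\]
By convexity, this point lies in $D_n$ when $\ell>\rho(\om)$.

The map $\Phi$ is injective. Indeed, let $x=\Phi(\om,\ell)\in D_n$. The convex function $y\mapsto|y|+|x-y|$ has gradient $\om-\om^*=2(\om\cdot\nu)\nu$ at $z(\om)$, and this is a negative multiple of $\nu$. So $z(\om)$ minimizes this function over $K_n$. The corresponding sublevel set is a nondegenerate ellipsoid, so the minimizer is unique. Thus $x$ determines $\om$, and then $\ell$.

Next we estimate the differential of $\Phi$. Let a dot denote differentiation along a tangent vector $\dot\om$ to the sphere. The vector $\dot z=\dot\rho\,\om+\rho\,\dot\om$ is tangent to $\partial K_n$. Hence $\dot z=\mathcal R\dot z=\dot\rho\,\om^*+\rho\,\mathcal R\dot\om$, and
\[
\dot\Phi=\rho\,\mathcal R\dot\om+(\ell-\rho)\,\dot\om^*\ \perp\ \om^*=\partial_\ell\Phi.
\]
Convexity gives $\dot z\cdot\dot\nu\ge0$. Differentiating $\om^*=\om-2(\om\cdot\nu)\nu$, we find
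\[
\rho\,\mathcal R\dot\om\cdot\dot\om^*=\dot z\cdot\dot\om^*=\rho|\dot\om|^2-2(\om\cdot\nu)\,\dot z\cdot\dot\nu\ge\rho|\dot\om|^2.
\]
It follows that $\dot\Phi\cdot\mathcal R\dot\om\ge\ell|\dot\om|^2$. Together with Step 1, this gives $|\dot\Phi|\sim\ell|\dot\om|$, uniformly for all $\ell\ge\rho$.

Thus $\Phi$ is a diffeomorphism onto a relatively open subset of $\overline{D_n}$. Its Jacobian $J$ satisfies $J\sim\ell^{d-1}$, and $J=\ell^{d-1}$ when $\ell=\rho$. Regard $\ell$, $\om$ and $b=(\ell^{d-1}/J)^{1/2}$ as functions of $x$. Then $\na\ell=\om^*$ and $\De\ell=\partial_\ell\log J$, so that
\begin{equation}\label{eq:eik}
|\na\ell|=1,\qquad\na\ell\cdot\na\om=0,\qquad2\na\ell\cdot\na b+\Big(\De\ell-\frac{d-1}\ell\Big)b=0.
\end{equation}
The map $\Phi$ is affine in $\ell$, and all its derivatives in $\om$ are $O(\ell)$. The inverse function theorem therefore gives, for $k\le2$,
\begin{equation}\label{eq:symbol}
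|x|\le\ell,\qquad|\na^k\ell|\les\ell^{1-k},\qquad|\na^k\om|+|\na^kb|\les\ell^{-k}.
\end{equation}

\smallskip
\emph{Step 3: The approximate solution.} For any triple $(\ell,\om,b)$ that satisfies \eqref{eq:eik} and \eqref{eq:symbol}, define
\[
U(t,x)=(2it)^{-d/2}e^{i\ell^2/4t}\,b\,\widehat\psi\Big(\frac{\ell\om}{2t}\Big),\qquad t>0.
\]
The relations \eqref{eq:eik} are the eikonal and transport equations for this ansatz. They give
\[
(i\partial_t+\De)U=(2it)^{-d/2}e^{i\ell^2/4t}\,\De\Big[b\,\widehat\psi\Big(\frac{\ell\om}{2t}\Big)\Big].
\]
On the support of $U$ we have $\ell\sim t$ and $|x|\les t$. By \eqref{eq:symbol},
\begin{equation}\label{eq:U}
\norm{(i\partial_t+\De)U(t)}_{L^2}\les t^{-2},\qquad\norm{U(t)}_{L^p}^p\les t^{d-dp/2}=t^{-2}.
\end{equation}

Let $U_0$ correspond to the triple $(|x|,x/|x|,1)$. Let $U_{\rm in}$ equal $U_0$ at the points of $\overline{D_n}$ that are visible from the origin, and zero at the other points. Let $U_{\rm re}$ correspond to the triple of Step 2, extended by zero outside the image of $\Phi$. Both functions are smooth on $\overline{D_n}$, because the support of $\widehat\psi$ avoids the glancing directions.

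At a boundary point $z(\om)$ the two triples coincide. At all other boundary points both functions vanish. Hence $\widetilde u=U_{\rm in}-U_{\rm re}$ satisfies the Dirichlet condition, and it obeys \eqref{eq:U}.

\smallskip
\emph{Step 4: Conclusion.} Fix $T$. For large $n$ we have $\widetilde u(T)=U_0(T)$, since $\ell\ge\delta_n$ on the image of $\Phi$. Also $u(T)\to e^{iT\De}\phi$ in $L^2$, by \eqref{eq:linweak}. Applying \eqref{eq:str} to $u-\widetilde u$ on $[T,\infty)$ and using \eqref{eq:U}, we obtain
\[
\limsup_n\norm u_{L^p((T,\infty)\times D_n)}\le C\norm{e^{iT\De}\phi-U_0(T)}_{L^2}+C_\psi\big(T^{-1}+T^{-1/p}\big),
\]
where $C$ does not depend on $\psi$. The large-time asymptotics of the free Schr\"odinger group give $\norm{e^{iT\De}\psi-U_0(T)}_{L^2}\to0$ as $T\to\infty$. So the right side has upper limit at most $C\ep$. Since $\ep$ is arbitrary, \eqref{eq:ext} follows.
\end{proof}

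\section{Global well-posedness and scattering}\label{sec:gwp}

\subsection{Weak scattering on varying domains}
We first show that passing to the incoming wave commutes with weak limits. This is the analogue of the weak scattering lemmas in \cite[Section 5.1]{Kwak}.

\begin{lem}\label{lem:scatter}
In the setting of Lemma \ref{lem:weak}, $v_n^-(t)\weak v^-(t)$ for every $t$.
\end{lem}

\begin{proof}
Let $\phi$ be a test function. By the definition of $v_n^-$,
\begin{align*}
&\big|\langle e^{iT\De_n}v_n(-T)-v_n^-(0),\phi\rangle_{\dot H^1}\big|\\
&\qquad\le\norm{(-\De_n)^{1/2}F(v_n)}_{L^{p'}_{t,x}}\norm{(-\De_n)^{1/2}e^{it\De_n}\phi}_{L^p(\{t<-T\}\times D_n)}.
\end{align*}
The first factor is bounded, by \eqref{eq:riesz}, \eqref{eq:SY} and \eqref{eq:nonlin}. By Lemma \ref{lem:ext}, the second factor tends to zero as $n\to\infty$ and then $T\to\infty$.

For fixed $T$, \eqref{eq:linweak} gives $e^{iT\De_n}v_n(-T)\weak e^{iT\De_D}v(-T)$. This limit converges to $v^-(0)$ in $\dot H^1$ as $T\to\infty$. Since $v_n^-(0)$ is bounded in $\dot H^1_0(D_n)$, we conclude that $v_n^-(0)\weak v^-(0)$. Another application of \eqref{eq:linweak} gives the claim for all $t$.
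\end{proof}

\subsection{Concentration at the boundary}
We prove the spacetime bound first on $\HH$ and then on $\Om$. In this subsection and the next, we work in one of two situations:
\begin{equation}\label{eq:setting}
D=\HH,\qquad\text{or}\qquad D=\Om\text{ and }L_\HH(E)<\infty\text{ for all }E<E_*.
\end{equation}
A \emph{symmetry} of $\HH$ is a map $u\mapsto\lambda^{\frac{d-2}2}u(\lambda^2t,y+\lambda x)$ with $\lambda>0$ and $y\in\partial\HH$. It acts on initial data in the obvious way. The only symmetry of $\Om$ is the identity.

\begin{prop}\label{prop:key}
Assume \eqref{eq:setting}. Let $E_0<E_*$ and $0<M<\infty$. Let $u_n$ be admissible solutions on $[0,T_n]\times D$ with $E(u_n)\le E_0$ and $\norm{u_n}_{S([0,T_n])}\to\infty$.

After passing to a subsequence and applying a symmetry to each $u_n$, we can find times $t_n\in[0,T_n]$ with $t_n\to t_*\in(0,\infty]$, and an admissible solution $v$ on $D$, defined on $I=[-t_*,0]\cap\R$, such that
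\[
M<\norm v_{S(I)}<\infty
\]
and
\[
u_n(t_n+s_n)\weak v(s)\quad\text{whenever }s_n\in[-t_n,0]\text{ and }s_n\to s\in\R.
\]
\end{prop}

\begin{proof}
We may increase $M$ so that $M\ge L_{\R^d}(E_0)$ and, if $D=\Om$, also $M\ge L_\HH(E_0)$.

\smallskip
\emph{Step 1: Concentration.} Starting from $t=0$, choose consecutive intervals $I_{n,1},I_{n,2},\dots$ with $\norm{u_n}_{S(I_{n,j})}=1$. For each $j$, the interval $I_{n,j}$ exists when $n$ is large. By Lemma \ref{lem:local}(b), $\norm{u_n}_{Y(I_{n,j})}\les1$.

Apply \eqref{eq:refined} with $N_0^2|I_{n,j}|$ equal to a small constant. We obtain $t_{n,j}\in I_{n,j}$, $x_{n,j}\in\R^d$ and $N_{n,j}>0$ such that
\begin{equation}\label{eq:conc}
N_{n,j}^2|I_{n,j}|\ge2c,\qquad|\langle\iota_{n,j}u_n(0),\varphi\rangle_{L^2}|\ge c.
\end{equation}
Here $c>0$ does not depend on $n$ or $j$, and
\[
\iota_{n,j}u(t,x)=N_{n,j}^{-\frac{d-2}2}u\big(t_{n,j}+N_{n,j}^{-2}t,\ x_{n,j}+N_{n,j}^{-1}x\big).
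\]
By \eqref{eq:conc}, the domain $D_{n,j}=N_{n,j}(D-x_{n,j})$ meets $B_1$. Also, the rescaled interval $N_{n,j}^2(I_{n,j}-t_{n,j})$ contains $[0,c]$ or $[-c,0]$. After a diagonal extraction in $n$, it contains a fixed one of these two intervals, which we call $J_j$.

\smallskip
\emph{Step 2: The first limit.} Let $u_{n,j}$ be the cutoff solution that equals $u_n$ on $[0,t_{n,j}]$ and is linear outside this interval. Its incoming wave is $e^{it\De_D}u_n(0)$, which does not depend on $j$.

For fixed $j$, the sequence $\iota_{n,j}u_{n,j}$ is bounded, because $\norm{u_n}_{S([0,t_{n,j}])}^q\le j$. After another diagonal extraction, we have $D_{n,j}\to D_j$ for every $j$, and $\iota_{n,j}u_{n,j}$ converges as in Lemma \ref{lem:weak} to a cutoff solution $(v_j,I_j)$ on $D_j$. By Lemma \ref{lem:energy}, $v_j$ is admissible on $I_j$ and has energy at most $E_0$ there. Moreover,
\begin{equation}\label{eq:nonzero}
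|\langle v_j(0),\varphi\rangle_{L^2}|\ge c,\qquad\norm{\na v_j}_{L^\infty L^2}\les1.
\end{equation}

By Lemma \ref{lem:scatter}, $v_j^-$ is the weak limit of $\iota_{n,j}\big(e^{it\De_D}u_n(0)\big)$. For each $n$, the intervals $I_{n,j}$ have disjoint interiors. Fatou's lemma and the Strichartz estimate thus give
\begin{equation}\label{eq:fatou}
\sum_j\norm{v_j^-}_{S(J_j)}^q\le\liminf_n\norm{e^{it\De_D}u_n(0)}_{S(\R)}^q<\infty.
\end{equation}

\smallskip
\emph{Step 3: The second limit.} We claim that $\norm{v_j}_{S(I_j)}>M$ for some $j$. Suppose not. Then $(v_j,I_j)$ is a bounded sequence of cutoff solutions, and each $D_j$ meets $B_1$ by \eqref{eq:nonzero}.

Pass to a subsequence in $j$ along which $J_j=J$ is constant, $D_j$ converges, and $v_j$ converges to a cutoff solution $v_*$ as in Lemma \ref{lem:weak}. By \eqref{eq:nonzero}, $v_*(0)\ne0$.

On the other hand, Lemma \ref{lem:scatter} shows that $v_*^-$ is the weak limit of $v_j^-$. By \eqref{eq:fatou}, $v_*^-$ vanishes on the time interval $J$. It is a linear solution, so it vanishes identically. This contradicts \eqref{eq:inj} and proves the claim.

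\smallskip
\emph{Step 4: The limit domain.} Fix $j$ with $\norm{v_j}_{S(I_j)}>M$. By the choice of $M$, the domain $D_j$ is not $\R^d$. If $D=\Om$, it is not a half-space either.

If $D=\Om$, it follows that $N_{n,j}$ converges in $(0,\infty)$ and that $x_{n,j}$ converges in $\R^d$. Undoing these convergent dilations and translations gives the conclusion, with $t_n=t_{n,j}$.

If $D=\HH$, it follows that $N_{n,j}(x_{n,j})_d$ converges. The spatial rescaling is then a symmetry of $\HH$ followed by a convergent translation. Undoing the translation gives the conclusion.
\end{proof}

\subsection{A Palais--Smale condition}
Assume \eqref{eq:setting}, and put
\[
E_c=\sup\{E<E_*:L_D(E)<\infty\}>0.
\]
Suppose that $E_c<E_*$, and fix $E_0\in(E_c,E_*)$.

\begin{prop}\label{prop:PS}
Let $u_n$ be admissible solutions on $[-T_n',T_n]\times D$ such that $\limsup_nE(u_n)\le E_c$ and
\[
\norm{u_n}_{S([-T_n',0])}\to\infty,\qquad\norm{u_n}_{S([0,T_n])}\to\infty.
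\]
Then there are symmetries $g_n$ such that a subsequence of $g_nu_n(0)$ converges in $\dot H^1_0(D)$. The limit has energy $E_c$.
\end{prop}

\begin{proof}
Let $\ep>0$ be small. Apply Proposition \ref{prop:key} with some $M\ge L_D(E_c-\ep)$, and let $g_n$ be the symmetries it provides. The resulting solution $v$ has $E(v)>E_c-\ep$. Write $w_n=g_nu_n$. By \eqref{eq:decouple},
\begin{equation}\label{eq:close}
\limsup_n\norm{\na(w_n(t_n+s_n)-v(s))}_{L^2}^2\le d\ep
\end{equation}
whenever $s_n\in[-t_n,0]$ and $s_n\to s\in\R$.

Suppose that $t_*=\infty$. By Lemma \ref{lem:local}(b), there is $T$ with $\norm{e^{it\De_D}v(-T)}_{Y((-\infty,0])}\le\ep$. By \eqref{eq:close}, for large $n$,
\[
\norm{e^{it\De_D}w_n(t_n-T)}_{Y((-\infty,0])}\les\ep^{1/2}.
\]
Lemma \ref{lem:local}(a) then bounds the $S$ norm of $w_n$ to the left of $t_n-T$. Since $t_n-T>0$ for large $n$, this contradicts the hypothesis.

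Hence $t_*<\infty$, and we may take $s_n=-t_n$. We have shown the following. For every small $\ep$, every subsequence has a further subsequence for which there are $g_n$ and $\phi_\ep$ with
\begin{equation}\label{eq:almost}
g_nu_n(0)\weak\phi_\ep,\quad E(\phi_\ep)>E_c-\ep,\quad\limsup_n\norm{\na(g_nu_n(0)-\phi_\ep)}_{L^2}^2\le d\ep.
\end{equation}

Use \eqref{eq:almost} once, with a fixed $\ep_0$ that is small in terms of $E_c$. After passing to the subsequence and applying the symmetries, we may assume that $u_n(0)\weak\phi:=\phi_{\ep_0}$. Now use \eqref{eq:almost} again with $\ep<\ep_0$. Then
\[
\limsup_n\norm{\na(g_n\phi-\phi_\ep)}_{L^2}\le2(d\ep_0)^{1/2}<\norm{\na\phi_\ep}_{L^2}.
\]
So no subsequence of $g_n\phi$ tends weakly to zero, and the parameters of $g_n$ stay in a compact set. Hence $\phi_\ep=g\phi$ for some symmetry $g$, and $E(\phi)>E_c-\ep$. Letting $\ep\to0$ and using \eqref{eq:decouple}, we obtain $E(\phi)=E_c$ and $u_n(0)\to\phi$ strongly.
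\end{proof}

By the definition of $E_c$, there are admissible solutions $u_n$ on compact intervals with $E(u_n)\le\min\{E_c+\frac1n,E_0\}$ and with $S$ norm tending to infinity. Split each interval into three pieces of equal $S$ norm, and let $J_n$ be the middle piece. Proposition \ref{prop:PS} gives:
\begin{equation}\label{eq:compact}
\parbox{0.84\textwidth}{For any $n_k\to\infty$ and any $t_k\in J_{n_k}$, a subsequence of $u_{n_k}(t_k)$ converges in $\dot H^1_0(D)$, modulo symmetries, to a function of energy $E_c$.}
\end{equation}
It remains to show that such a sequence cannot exist.

\subsection{The half-space}

\begin{prop}\label{prop:half}
For either sign, $L_\HH(E)<\infty$ for all $E<E_*$.
\end{prop}

\begin{proof}
Suppose not, and take $u_n$ and $J_n$ as in \eqref{eq:compact}, with $D=\HH$. Put $M=L_{\R^d}(E_0)+1$. Call an interval $I\subset J_n$ a \emph{window} if $\norm{u_n}_{S(I)}=M$.

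\smallskip
\emph{Step 1: Compactness of windows.} Take any sequence of windows $I_n\subset J_n$, possibly along a subsequence of $n$. We claim that time translations and symmetries map $I_n$ to $[0,1]$ in such a way that, along a further subsequence,
\begin{equation}\label{eq:window}
u_n\to v\quad\text{in }C([0,1];\dot H^1_0)\cap S([0,1]).
\end{equation}
Here $v$ is an admissible solution with $E(v)=E_c$ and $\norm v_{S([0,1])}=M$.

By \eqref{eq:compact}, we may assume that $I_n=[0,\tau_n]$, that $u_n(0)$ converges strongly, and that $\tau_n\to\tau\in[0,\infty]$. By \eqref{eq:short}, $\tau>0$. Apply Lemma \ref{lem:weak} to the cutoff solutions that extend $u_n|_{I_n}$, and let $v$ be the limit. It has energy $E_c$ on $[0,\tau]\cap\R$. By \eqref{eq:decouple}, $u_n(s_n)\to v(s)$ strongly whenever $s_n\in I_n$ and $s_n\to s\in\R$.

Suppose that $\tau=\infty$. By Lemma \ref{lem:local}(b), the norm $\norm{e^{it\De_\HH}v(T)}_{Y([0,\infty))}$ is small for some large $T$. Since $u_n(T)\to v(T)$, Lemma \ref{lem:local}(a) bounds the $S$ norm of $u_n$ to the right of $T$. This is impossible, since the $S$ norm of $u_n$ to the right of $J_n$ tends to infinity.

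So $0<\tau<\infty$, and a convergent dilation makes $\tau_n=1$. The convergence is then uniform in $\dot H^1$. The $Y$ norms are bounded, so \eqref{eq:SY} gives convergence in $S$. This proves \eqref{eq:window}.

\smallskip
\emph{Step 2: Three properties of windows.} Let $h_n$ be the boundary source of $u_n$ in \eqref{eq:flux}. We claim that there are $c,A_0>0$ such that, for large $n$, every window $I=[t_0,t_0+\lambda^2]\subset J_n$ satisfies
\begin{align}
\norm{h_n}_{L^2(I\times\partial\HH)}^2&\ge c\lambda,\label{eq:w1}\\
m_R(u_n(t_0))&\ge c\lambda\quad\text{for }R\ge A_0\lambda.\label{eq:w2}
\end{align}
We also claim that, for any sequence of windows $[t_n,t_n+\lambda_n^2]\subset J_n$,
\begin{equation}\label{eq:w3}
m_{R_n}(u_n(t_n))=o(R_n)\quad\text{if }R_n/\lambda_n\to\infty.
\end{equation}

All three statements are invariant under symmetries. We may therefore argue by contradiction along a sequence that satisfies \eqref{eq:window}.

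If \eqref{eq:w1} fails, then $h_n\to0$ in $L^2([0,1]\times\partial\HH)$. By \eqref{eq:flux}, the extension of $v$ by zero then solves the equation on $(0,1)\times\R^d$ in the sense of distributions. As in the proof of Lemma \ref{lem:weak}, it is a solution on $\R^d$. It is admissible, its energy is $E_c<E_0$, and its $S$ norm is $M>L_{\R^d}(E_0)$. This is a contradiction.

If \eqref{eq:w2} fails for all $c$ and $A_0$, then some limit $v$ has $m_R(v(0))=0$ for every $R$. This contradicts $E(v)=E_c>0$.

Finally, \eqref{eq:w3} follows from \eqref{eq:hardy} and the strong convergence $u_n(0)\to v(0)$.

\smallskip
\emph{Step 3: Conclusion.} The interval $J_n$ contains $k_n\to\infty$ consecutive windows. Let their lengths be $\lambda_1^2,\dots,\lambda_{k_n}^2$, let $I$ be their union, and put $\Lambda=\max_i\lambda_i$. By \eqref{eq:w1} and \eqref{eq:flux},
\[
\sum_i\lambda_i\les|I|^{1/2}=\Big(\sum_i\lambda_i^2\Big)^{1/2}\le\Big(\Lambda\sum_i\lambda_i\Big)^{1/2}.
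\]
Hence $\sum_i\lambda_i\les\Lambda$. It follows that $|I|\les\Lambda^2$ and $\min_i\lambda_i\les\Lambda/k_n$.

Let $R=A\Lambda$, where $A\ge A_0$ is a large constant independent of $n$. Apply \eqref{eq:w2} to the longest window, and then use \eqref{eq:mass}. For all $t\in I$ we get
\[
m_R(u_n(t))\ge c\Lambda-C\Lambda/A\ge\frac c{2A}R.
\]
This contradicts \eqref{eq:w3} applied to the shortest window.
\end{proof}

\subsection{Proof of Theorem \ref{thm:def} and Theorem \ref{thm:foc}}
By Proposition \ref{prop:half}, the assumption \eqref{eq:setting} holds for $D=\Om$. Suppose that $E_c<E_*$, and take $u_n$ and $J_n$ as in \eqref{eq:compact}. Now there are no symmetries to factor out. We record three consequences.

First, the small-data theory gives $\norm{\na u_n(t)}_{L^2}\gtrsim1$ on $J_n$ for large $n$.

Second, \eqref{eq:compact} and the Sobolev and Hardy inequalities give
\[
\lim_{R\to\infty}\limsup_{n\to\infty}\sup_{t\in J_n}\int_{|x|>R}|\na u_n|^2+|u_n|^{2^*}+\frac{|u_n|^2}{|x|^2}\,dx=0.
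\]

Third, $|J_n|\to\infty$. Otherwise, along a subsequence, $J_n$ would contain subintervals whose lengths tend to zero and on which the $S$ norms tend to infinity. This is excluded by \eqref{eq:compact} and \eqref{eq:short}.

Fix $R$ so large that the last term of \eqref{eq:virial} on $J_n$ can be absorbed into the left side for all large $n$. Then $|J_n|\les R^2$, which is a contradiction. Hence $L_\Om(E)<\infty$ for all $E<E_*$.

By Lemma \ref{lem:local} and Lemma \ref{lem:energy}, every admissible solution is therefore global, satisfies \eqref{eq:main}, and scatters.

It remains to prove continuous dependence. Let $u_n(0)\to u(0)$ in $\dot H^1_0$, with $u(0)$ admissible. For large $n$, the solutions $u_n$ form a bounded sequence of cutoff solutions with $I_n=\R$. Lemma \ref{lem:weak} and uniqueness give $u_n(s_n)\weak u(s)$ whenever $s_n\to s$. Since $E(u_n)\to E(u)$, \eqref{eq:decouple} makes this convergence strong. Thus $u_n\to u$ in $\dot H^1_0$, locally uniformly in time. \qed

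\begin{rem}\label{rem:sharp}
For $\mu=-1$, we have $L_\Om(E)\to\infty$ as $E\uparrow E(W)$. To see this, approximate the admissible functions $(1-\frac1n)W$ by admissible $\phi_n\in C_c^\infty(\R^d)$ with $\phi_n\to W$ in $\dot H^1$. Choose $|y_n|\to\infty$ so fast that $\phi_n(\cdot-y_n)$ is supported in $\Om$. If the corresponding solutions had bounded $S(\R)$ norms, then Lemma \ref{lem:weak} would give a solution on $\R^d$ with data $W$ and finite $S(\R)$ norm. This is impossible, since $W$ is stationary.
\end{rem}

\end{document}
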